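\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\AR}{\widetilde{R}}
\DeclareMathOperator{\linspan}{span}
\DeclareMathOperator{\dist}{dist}

\title{Asymptotic Tensor Rank and Two-Server Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic question about asymptotic tensor rank is which values it takes. The
simplest conceivable answer is that it always equals the largest flattening
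rank. This would make it discrete and would give $\omega=2$ for the exponent of
matrix multiplication.

We prove a general theorem that turns linear two-server schemes for private
information retrieval, with additively shared queries, into upper bounds on the
asymptotic rank of all order-three tensors. It has the following consequences
over any field. (1) Schemes for $m$ symbols with storage $m^{1+o(1)}$ and work
$m^{o(1)}$ would force asymptotic rank to equal the largest flattening rank.
Equivalently, one $n\times n\times n$ tensor of asymptotic rank above $n$ gives
a polynomial lower bound for these schemes. (2) Storage $m^{1+o(1)}$ and work
$m^{\beta}$, with $\beta\le1$, would give $\omega\le 6/(3-2\beta)$.
(3) Unconditionally, Strassen's exponent $2\omega/3$ for arbitrary tensors can
be lowered whenever $\omega>2$.

The proof spreads many shifted copies of a tensor over a finite abelian group
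and splits the result into two parts, one for each server.
\end{abstract}

\tableofcontents

\section{Introduction}

The asymptotic rank of an order-three tensor $T$ is
$\AR(T)=\lim_{N\to\infty}\R(T^{\boxtimes N})^{1/N}$, where $\R$ is tensor rank
and $\boxtimes$ is the Kronecker product. For the $2\times2$ matrix
multiplication tensor it equals $2^\omega$. Bri\"et, Christandl, Leigh, Shpilka
and Zuiddam \cite{BCLSZ} studied the set of values of this parameter and showed
that it has no accumulation points when the coefficients come from a fixed
finite set. They left open that the values might all be integers, and they drew
attention to the following problem.

\begin{problem}[{\cite[Open Problem 15.5]{BCS}}]\label{prob:main}
Is there a tensor $T\in\FF^n\otimes\FF^n\otimes\FF^n$ with $\AR(T)>n$?
\end{problem}

Let $\sigma$ be the least number such that $\AR(T)\le n^\sigma$ for all $n$ and
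all $T\in\FF^n\otimes\FF^n\otimes\FF^n$. Problem~\ref{prob:main} asks whether
$\sigma>1$. In this paper we bound $\sigma$ in terms of a data structure problem
from cryptography. We first describe the two subjects.

\subsubsection*{Previous work on the asymptotic rank of arbitrary tensors}

Strassen \cite{Str88} proved that $\sigma\le2\omega/3$, by writing an arbitrary
tensor as a restriction of a rectangular matrix multiplication tensor. OpenAI
\cite{OpenAI} recently proved $\omega\le9/4$ over the complex numbers, and this
holds over every field (see \cite{DLSW}), so $\sigma\le3/2$. Alman and Li
\cite{AL} showed that $\AR(T)$ is strictly below $n^{2\omega/3}$ for $n\ge3$.
Their saving is of lower order and leaves the exponent unchanged. Kaski and
Micha{\l}ek \cite{KM} constructed explicit tensors that capture $\sigma$.
Christandl, Hoeberechts, Nieuwboer, Vrana and Zuiddam \cite{CHNVZ} proved that
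the sublevel sets of $\AR$ are Zariski closed and that its values are
well-ordered. By work of Bj\"orklund and Kaski \cite{BK} and Pratt \cite{Pratt},
the equality $\sigma=1$ would contradict the set cover conjecture.

\subsubsection*{Private information retrieval with preprocessing}

In two-server private information retrieval \cite{CGKS}, two servers hold the
same list of $m$ symbols. A user wants one of the symbols, and neither server
may learn which. Beimel, Ishai and Malkin \cite{BIM} let the servers store an
encoding of the list, so that they can answer after reading only a small part of
it. We use the following linear form of this model.

\begin{definition}\label{def:scheme}
Let $y_i$, for $i$ in a set $I$ of size $m$, be the coordinate functions on
$\FF^I$. An \emph{additive scheme} for $m$ symbols consists of
\begin{itemize}
\item linear forms $f_s$ on $\FF^I$, indexed by a finite set $\Sigma$,
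\item a finite abelian group $G$ and elements $w_i\in G$ for $i\in I$,
\item subsets $Q_1(a),Q_2(a)\subseteq\Sigma$ for $a\in G$,
\end{itemize}
such that for all $i\in I$ and $a\in G$ we have
\begin{equation}\label{eq:decode}
y_i\in\linspan\{f_s : s\in Q_1(a)\cup Q_2(a+w_i)\}.
\end{equation}
Its \emph{storage} is $|\Sigma|$. Its \emph{work} is the largest size of a set
$Q_1(a)$ or $Q_2(a)$.
\end{definition}

To retrieve $y_i$, the user picks $a\in G$ uniformly and sends $a$ to the first
server and $a+w_i$ to the second. Each server sees a uniform element of $G$ and
returns the stored values that it selects. We put no bound on the size of $G$.

Henzinger and Ragavan \cite{HR} achieve storage $m^{1+o(1)}$ and work
$O(m^{0.82})$ with two servers (see also \cite{HRb}). If the number of servers
may grow, storage $m^{1+o(1)}$ and work $m^{o(1)}$ are possible \cite{LLFP}.

\subsubsection*{New results}

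\begin{itemize}
\item We prove that every additive scheme gives an upper bound on the asymptotic
rank of all tensors.
\item We deduce that schemes with almost linear storage and subpolynomial work
would make asymptotic rank integer-valued and give $\omega=2$. In the other
direction, a positive answer to Problem~\ref{prob:main} gives a polynomial lower
bound for additive schemes.
\item As an unconditional application, we lower Strassen's exponent $2\omega/3$
whenever $\omega>2$.
\end{itemize}
These results fall short of settling the main questions of \cite{BCLSZ}. We do
not answer Problem~\ref{prob:main}, our statement on discreteness over infinite
fields is conditional, and we prove nothing about asymptotic subrank.

\subsection{Upper bounds from retrieval schemes}

Fix a field $\FF$. We call a pair $(\alpha,\beta)$ \emph{achievable} if for
infinitely many $m$ there is an additive scheme over $\FF$ for $m$ symbols with
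storage at most $m^{\alpha+o(1)}$ and work at most $m^{\beta+o(1)}$.

\begin{theorem}\label{th:main}
If $(\alpha,\beta)$ is achievable, then
\[
\sigma\le\max_{p\in\{2/3,\ \omega/3\}}\bigl((1-p)\alpha+p(1+\beta)\bigr).
\]
If moreover $2\beta<2\alpha+1$, then
\[
\omega\le\frac{6\alpha}{2\alpha+1-2\beta}.
\]
\end{theorem}

The pair $(1,1)$ is trivially achievable. An achievable pair $(1,\beta)$ with
$\beta<1/6$ would give $\omega<9/4$. At the extreme we obtain a complete
description of asymptotic rank.

\begin{corollary}\label{cor:dichotomy}
If $(1,0)$ is achievable over $\FF$, then the asymptotic rank of every
order-three tensor over $\FF$ equals its largest flattening rank. In particular,
its values have no accumulation points, and $\omega=2$.

If some $T\in\FF^n\otimes\FF^n\otimes\FF^n$ with $n\ge2$ has
$\AR(T)=n^{1+\delta}$, then every achievable pair satisfies
$\max\{\alpha-1,\beta\}\ge\delta$.
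\end{corollary}

\subsection{An unconditional application}

The scheme of \cite{HR} is too weak to beat Strassen's bound through
Theorem~\ref{th:main}. However, in that scheme similar queries read similar sets
of cells. Theorem~\ref{th:main} follows from a more general statement,
Theorem~\ref{th:general}, which can make use of this overlap. It gives the
following bounds.

\begin{theorem}\label{th:uncond}
Over any field,
\[
\sigma\le\frac{2\omega}{3}-\frac{(\omega-2)^2}{19}
\qquad\text{and}\qquad \sigma<1.465 .
\]
\end{theorem}

The second bound uses $\omega\le9/4$. We include these bounds to show that the
reduction has force with existing schemes, and we do not claim that they are
close to optimal.

Several ingredients come from earlier work. Lemma~\ref{lem:separate} is the
separation principle of \cite{OpenAI}, with the proof given in \cite{DLSW} (see
also \cite{Li}). The scheme in Section~\ref{sec:cube} is a version of the
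polynomial schemes of \cite{BIM,HR}, and its split by degree also appears in the
lemma of Croot, Lev and Pach \cite{CLP}. Covering close pairs by random balls is
familiar from nearest neighbour search \cite{Dub}. Hrube\v{s}'s sum-of-squares
formulas \cite{Hru} suggested looking for two tensors that are each cheap and
whose unwanted terms cancel.

\subsection{Tensor preliminaries}\label{subsec:prelim}

Asymptotic rank, and hence $\omega$, does not change under field extension
\cite[Theorem~3.10]{Str88}. An additive scheme remains one over any larger
field. We therefore assume from now on that $\FF$ is algebraically closed.

\subsubsection*{Restriction and degeneration}

We write tensors as trilinear forms in three groups of variables $x,y,z$, one
group for each leg. A \emph{restriction} of $T$ is obtained by a linear
substitution within each group. A tensor $S$ is a \emph{degeneration} of $T$ if
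such a substitution, with Laurent polynomials in $\eps$ as coefficients, turns
$T$ into $S+O(\eps)$. We write $\langle r\rangle=\sum_{j=1}^r x_jy_jz_j$ and
\[
M_1(r)=\sum_{j=1}^r x\,y_jz_j,\qquad
M_2(r)=\sum_{j=1}^r x_j\,y\,z_j,\qquad
M_3(r)=\sum_{j=1}^r x_jy_j\,z .
\]
The $2\times2$ matrix multiplication tensor is
$M_1(2)\boxtimes M_2(2)\boxtimes M_3(2)$.

\subsubsection*{Spectral points}

A \emph{spectral point} is a map $F$ from tensors to nonnegative reals that is
additive under direct sum, multiplicative under $\boxtimes$, monotone under
restriction, and satisfies $F(\langle r\rangle)=r$. Since $S+S'$ is a
restriction of $S\oplus S'$, we have $F(S+S')\le F(S)+F(S')$. We use the
following results of Strassen \cite{Str87,Str88}, which are also collected in
\cite[Section~4]{AL}.

\begin{lemma}\label{lem:spectrum}
For every tensor $T$ we have $\AR(T)=\max_F F(T)$, where $F$ runs over the
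spectral points. Every spectral point $F$ is monotone under degeneration, and
there are $p_1,p_2,p_3\in[0,1]$ with $2\le p_1+p_2+p_3\le\omega$ such that
$F(M_\ell(r))=r^{p_\ell}$ for all $\ell$ and $r$.
\end{lemma}

We call $p_1,p_2,p_3$ the \emph{exponents} of $F$. Composing $F$ with a
permutation of the legs gives a spectral point with permuted exponents. So when
we bound $F$ on all of $\FF^n\otimes\FF^n\otimes\FF^n$, we may put the exponents
in any order. Every tensor $T$ in this space is a restriction of
$M_1(n)\boxtimes M_2(n)=\sum_{i,j}x_iy_jz_{i,j}$, so
\begin{equation}\label{eq:strassen}
F(T)\le n^{p_1+p_2}.
\end{equation}
Taking $p_3$ to be the largest exponent gives Strassen's bound
$\sigma\le2\omega/3$.

\section{Shifted copies of a tensor}\label{sec:lift}

In this section we replace a tensor by a larger one that carries an action of a
group, and we show that the larger tensor is worth many copies of the original.

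Let $T\in\FF^d\otimes\FF^I\otimes\FF^d$. We write
$T=\sum_{i\in I}y_i\,x^\top T_i\,z$ with $d\times d$ matrices $T_i$. Let $G$ be
a finite abelian group and let $w_i\in G$ for $i\in I$. We define
\[
T^w=\sum_{a\in G}\sum_{i\in I} y_i\; x_a^\top T_i\, z_{a+w_i},
\]
where every $x_a$ and $z_a$ is a vector of $d$ new variables.

\begin{theorem}\label{th:lift}
For every spectral point $F$ we have $F(T^w)\ge\frac12|G|^{p_2}F(T)$.
\end{theorem}

We first remove the shifts. This costs a rescaling of the variables $y_i$ that
differs from copy to copy.

\begin{lemma}\label{lem:triangular}
Let $K=|G|$. There are nonzero scalars $\lambda_{j,i}$ such that $T^w$
degenerates to
\[
\sum_{j=1}^K\sum_{i\in I}\lambda_{j,i}\,y_i\;x_j^\top T_i\,z_j .
\]
\end{lemma}

\begin{proof}
The coefficient of $y_i$ in $T^w$ is the matrix $P_i\otimes T_i$, where $P_i$ is
the permutation matrix of translation by $w_i$. The $P_i$ commute and are
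invertible. So after a common conjugation they are upper triangular with nonzero
diagonal entries $\lambda_{1,i},\dots,\lambda_{K,i}$. This conjugation is a
change of basis in the first and third legs. Now multiply $x_j$ by $\eps^{-j}$
and $z_j$ by $\eps^{j}$. The diagonal blocks are unchanged, and the blocks above
the diagonal acquire positive powers of $\eps$.
\end{proof}

The $K$ summands share their second leg, so we cannot undo all the rescalings at
once. The next lemma shows that this hardly affects the value of a spectral
point.

\begin{lemma}[\cite{OpenAI,DLSW}]\label{lem:separate}
Let $S=\sum_{j=1}^K S_j(x_j,y,z_j)$, where the groups of variables $x_j$ are
disjoint and so are the groups $z_j$. For every spectral point $F$ we have
\[
(2K-1)\,F(S)\ge K^{p_2}\sum_{j=1}^K F(S_j).
\]
\end{lemma}

\begin{proof}
The polynomial multiplication tensor $P=\sum_{u,v=1}^K x_uy_vz_{u+v}$ has rank
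at most $2K-1$, by interpolation. We have
\[
S\boxtimes P=\sum_{j,u,v=1}^K S_j(x_{j,u},\,y_v,\,z_{j,u+v}).
\]
Multiply $x_{j,u}$ by $\eps^{j^2+2ju}$, $y_v$ by $\eps^{v^2}$, and $z_{j,t}$ by
$\eps^{-2jt}$. The summand $(j,u,v)$ is then multiplied by $\eps^{(v-j)^2}$.
Hence $S\boxtimes P$ degenerates to
\[
\sum_{j=1}^K\sum_{u=1}^K S_j(x_{j,u},\,y_j,\,z_{j,u+j}),
\]
which is the direct sum of the tensors $S_j\boxtimes M_2(K)$. Applying $F$ gives
the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lift}]
Apply Lemma~\ref{lem:separate} to the tensor of Lemma~\ref{lem:triangular}. Each
$S_j$ is isomorphic to $T$, because the $\lambda_{j,i}$ are nonzero. Thus
$(2K-1)F(T^w)\ge K^{1+p_2}F(T)$.
\end{proof}

\section{From retrieval schemes to asymptotic rank}\label{sec:general}

In this section we bound $F(T^w)$ from above when the shifts $w_i$ belong to an
additive scheme. Together with Theorem~\ref{th:lift} this bounds $F(T)$. We then
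derive Theorem~\ref{th:main} and Corollary~\ref{cor:dichotomy}.

\subsection{General upper bound}

The \emph{access sets} of an additive scheme are
\[
E_\ell=\{(a,s)\in G\times\Sigma : s\in Q_\ell(a)\}\qquad(\ell=1,2).
\]
A \emph{rectangle} is a nonempty set $A\times B\subseteq G\times\Sigma$. A family
of rectangles \emph{covers} $E_\ell$ if its union contains $E_\ell$. The
rectangles need not lie inside $E_\ell$.

\begin{theorem}\label{th:general}
Take an additive scheme with index set $I$, and let $\mathcal R_1$ and
$\mathcal R_2$ be families of rectangles that cover $E_1$ and $E_2$. For every
$T\in\FF^d\otimes\FF^I\otimes\FF^d$ and every spectral point $F$ we have
\[
F(T)\le 2\Bigl(\frac d{|G|}\Bigr)^{p_2}
\Bigl(\sum_{A\times B\in\mathcal R_1}|A|^{p_2}|B|^{p_1}
+\sum_{A\times B\in\mathcal R_2}|A|^{p_2}|B|^{p_3}\Bigr).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:decode}, for all $a$ and $i$ there are scalars with
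\[
y_i=\sum_{s\in Q_1(a)}\mu_{a,i,s}\,f_s(y)
+\sum_{s\in Q_2(a+w_i)}\nu_{a,i,s}\,f_s(y).
\]
We substitute this in the summand $(a,i)$ of $T^w$. In the terms from the second
sum we use $c=a+w_i$ as the summation index. This gives $T^w=S_1+S_2$ with
\[
S_1=\sum_{(a,s)\in E_1} f_s(y)\;x_a^\top Z_{a,s},\qquad
S_2=\sum_{(c,s)\in E_2} f_s(y)\;X_{c,s}^\top z_c,
\]
where
\[
Z_{a,s}=\sum_{i\in I}\mu_{a,i,s}\,T_i\,z_{a+w_i},\qquad
X_{c,s}=\sum_{i\in I}\nu_{c-w_i,i,s}\,T_i^\top x_{c-w_i}.
\]
The entries of $Z_{a,s}$ are linear forms on the third leg, and those of
$X_{c,s}$ are linear forms on the first leg. So in each part the coefficients of
$T$ have been moved into a substitution on a single leg.

Assign every element of $E_1$ to one rectangle of $\mathcal R_1$ that contains
it. The sum of the terms of $S_1$ assigned to $A\times B$ is a restriction of
\[
\sum_{a\in A}\sum_{s\in B}y_s\;x_a^\top z_{a,s}
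\;\cong\; M_2(d|A|)\boxtimes M_1(|B|).
\]
Indeed, we replace $y_s$ by $f_s(y)$, and we replace $z_{a,s}$ by $Z_{a,s}$ if
$(a,s)$ was assigned to this rectangle and by zero otherwise. By subadditivity,
\[
F(S_1)\le\sum_{A\times B\in\mathcal R_1}(d|A|)^{p_2}|B|^{p_1}.
\]
In the same way, the part of $S_2$ assigned to $A\times B\in\mathcal R_2$ is a
restriction of
\[
\sum_{c\in A}\sum_{s\in B}y_s\;x_{c,s}^\top z_c
\;\cong\; M_2(d|A|)\boxtimes M_3(|B|),
\]
so $F(S_2)\le\sum_{A\times B\in\mathcal R_2}(d|A|)^{p_2}|B|^{p_3}$. The claim
follows from $F(T^w)\le F(S_1)+F(S_2)$ and Theorem~\ref{th:lift}.
\end{proof}

\subsection{Storage and work}

For the simplest cover, the size of the group cancels from the bound.

\begin{lemma}\label{lem:storage-work}
Suppose there is an additive scheme for $m$ symbols with storage $L$ and work
$q$. For every $T\in\FF^d\otimes\FF^m\otimes\FF^d$ and every spectral point $F$
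we have
\[
F(T)\le4\,L^{1-p_2}(dq)^{p_2}.
\]
\end{lemma}

\begin{proof}
Cover $E_\ell$ by the nonempty sets $A_s\times\{s\}$, where
$A_s=\{a:s\in Q_\ell(a)\}$. There are at most $L$ of them, and
$\sum_s|A_s|\le q|G|$. Since $0\le p_2\le1$, concavity shows that the sum of
$|A_s|^{p_2}$ over these rectangles is at most $L^{1-p_2}(q|G|)^{p_2}$. Now
apply Theorem~\ref{th:general}.
\end{proof}

\begin{example}
Let $G=\Sigma$ be the group of subsets of $I$ under symmetric difference. Put
$f_s=\sum_{i\in s}y_i$, $w_i=\{i\}$ and $Q_1(a)=Q_2(a)=\{a\}$. Then
$f_{a+w_i}-f_a=\pm y_i$, so this is a scheme with storage $2^m$ and work $1$. By
Lemma~\ref{lem:storage-work}, every $T\in\FF^d\otimes\FF^m\otimes\FF^d$ with
$d\ge2^m$ has $\AR(T)\le4d$. Adding up the ranks of the slices gives only $md$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $n\ge2$, let $T\in\FF^n\otimes\FF^n\otimes\FF^n$ be nonzero, and let $F$ be
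a spectral point. Take one of the given schemes for $m$ symbols and put
$N=\lfloor\log_nm\rfloor$. After padding with zeros, $T^{\boxtimes N}$ lies in
$\FF^m\otimes\FF^m\otimes\FF^m$. Lemma~\ref{lem:storage-work} gives
\[
F(T)^N\le 4\,m^{(1-p_2)\alpha+p_2(1+\beta)+o(1)}.
\]
Letting $m$ grow, we get $\log_nF(T)\le(1-p_2)\alpha+p_2(1+\beta)$. By permuting
the legs, the same holds with $p_1$ or $p_3$ in place of $p_2$. Averaging the
three inequalities gives
\begin{equation}\label{eq:average}
\log_nF(T)\le(1-p)\alpha+p(1+\beta),\qquad p=\tfrac13(p_1+p_2+p_3).
\end{equation}
The right-hand side is affine in $p$, and $2/3\le p\le\omega/3$. So the bound on
$\sigma$ follows from Lemma~\ref{lem:spectrum}.

For the bound on $\omega$, let $T$ be the $2\times2$ matrix multiplication
tensor, so that $n=4$, and choose $F$ with $F(T)=2^\omega$. Then $p=\omega/3$,
and \eqref{eq:average} reads
$\omega/2\le\alpha+(\omega/3)(1+\beta-\alpha)$. This rearranges to
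$\omega(2\alpha+1-2\beta)\le6\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Theorem~\ref{th:main} gives $\sigma\le\max\{\alpha,1+\beta\}$ for every
achievable pair, which proves the second statement. If $(1,0)$ is achievable,
then $\sigma\le1$. A tensor with largest flattening rank $n$ is equivalent to
one in $\FF^n\otimes\FF^n\otimes\FF^n$, so its asymptotic rank is at most $n$.
It is also at least $n$, since the flattening ranks are spectral points.
\end{proof}

\section{Finite differences and covering by balls}\label{sec:cube}

In this section we apply Theorem~\ref{th:general} to an explicit scheme on the
Boolean cube. Its access sets consist of pairs of nearby points, and we cover
them by products of two equal balls.

Let $h$ be the binary entropy function. We define
\[
\varphi(\xi)=1-h\Bigl(\frac{1-\xi}2\Bigr),\qquad
g(\rho,\xi)=(1-\rho)\,\varphi\Bigl(\frac \xi{1-\rho}\Bigr)
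\qquad(0\le \xi<1-\rho).
\]

\begin{theorem}\label{th:cube}
Let $\rho_1,\rho_2>0$ with $\kappa=\rho_1+\rho_2\le1/2$, let
$0\le \xi<1-\max\{\rho_1,\rho_2\}$, and put $H=1-\varphi(\xi)$. For every
$n\ge2$, every nonzero $T\in\FF^n\otimes\FF^n\otimes\FF^n$ and every spectral
point $F$ we have
\[
h(\kappa)\log_nF(T)\le\bigl(h(\kappa)+H-1\bigr)p_2
+\max\bigl\{g(\rho_1,\xi)+Hp_1,\ g(\rho_2,\xi)+Hp_3\bigr\}.
\]
\end{theorem}

\subsection{The scheme}

We identify $\{0,1\}^t$ with the group of subsets of $[t]$ under symmetric
difference. We write $\dist$ for Hamming distance and $B(u,r)$ for the ball of
radius $r$ around $u$.

\begin{lemma}\label{lem:scheme}
Let $k\le t$ and $r_1+r_2\ge k$. Let $I$ be the set of $k$-subsets of $[t]$, and
put
\[
G=\Sigma=\{0,1\}^t,\qquad w_S=S,\qquad
f_s=\sum_{S\in I,\ S\subseteq s}y_S,\qquad Q_\ell(a)=B(a,r_\ell).
\]
This is an additive scheme over any field.
\end{lemma}

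\begin{proof}
Fix $a\in G$ and $S\in I$. Let $C$ be the subcube of points that agree with $a$
outside $S$. We claim that
\[
\sum_{s\in C}(-1)^{|S\setminus s|}f_s=y_S .
\]
Only one $s\in C$ contains $S$, and it has sign $+1$, so $y_S$ has coefficient
one. If $S'\in I$ differs from $S$, then there is a $j\in S\setminus S'$, because
$|S|=|S'|$. Flipping coordinate $j$ of $s$ changes the sign and does not affect
whether $S'\subseteq s$. So $y_{S'}$ has coefficient zero, and the claim holds.

Every $s\in C$ satisfies $\dist(a,s)+\dist(s,a+S)=k$. Hence $s$ lies in
$B(a,r_1)$ or in $B(a+S,r_2)$, which proves \eqref{eq:decode}.
\end{proof}

\subsection{Covering close pairs}

\begin{lemma}\label{lem:cover}
Fix $0<\rho<1$ and $0\le \xi<1-\rho$, and put $\mu=(1-\xi)/2$. As $t\to\infty$,
the pairs $(a,s)$ with $\dist(a,s)\le\lceil\rho t\rceil$ can be covered by at
most $2^{(g(\rho,\xi)+o(1))t}$ rectangles of the form
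$B(u,\mu t)\times B(u,\mu t)$.
\end{lemma}

\begin{proof}
Put $r=\lceil\rho t\rceil$ and $b=\lfloor\mu t-(r+1)/2\rfloor$. Since
$\rho/2<\mu\le1/2$, we have $0\le b\le t-r$ for large $t$. Fix a pair $(a,s)$ at
distance $j\le r$, and a set $D$ of $r$ coordinates that includes those where
$a$ and $s$ differ. Consider the points $u$ that differ from $a$
\begin{itemize}
\item in exactly $\lfloor j/2\rfloor$ of the $j$ coordinates where $a$ and $s$
differ,
\item in at most half of the other $r-j$ coordinates of $D$,
\item in exactly $b$ coordinates outside $D$.
\end{itemize}
Each such $u$ is within distance $\lceil j/2\rceil+(r-j)/2+b\le\mu t$ of both
$a$ and $s$. There are at least $\frac{2^j}{j+1}\,2^{r-j-1}\binom{t-r}b$ of
them. So the rectangle of a uniformly random $u$ contains $(a,s)$ with
probability at least
\[
\pi=\frac{2^{r-t-1}}{t+1}\binom{t-r}{b}.
\]
The ratio $b/(t-r)$ tends to $\frac12\bigl(1-\frac \xi{1-\rho}\bigr)$, so
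$\pi=2^{-(g(\rho,\xi)+o(1))t}$. If we choose $\lceil2t/\pi\rceil$ independent
centres, the expected number of uncovered pairs is at most $4^te^{-2t}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cube}]
Use the scheme of Lemma~\ref{lem:scheme} with $k=\lfloor\kappa t\rfloor$ and
$r_\ell=\lceil\rho_\ell t\rceil$. Put $N=\lfloor\log_n\binom tk\rfloor$ and
$d=n^N$, so that $d=2^{(h(\kappa)+o(1))t}$. After padding the second leg with
zeros, $T^{\boxtimes N}$ lies in $\FF^d\otimes\FF^I\otimes\FF^d$.

Cover both access sets by Lemma~\ref{lem:cover}. The balls in these covers have
at most $2^{h(\mu)t}=2^{Ht}$ elements. Theorem~\ref{th:general} therefore gives
\[
F(T)^N\le 2^{o(t)}\,2^{(h(\kappa)-1+H)p_2t}
\Bigl(2^{(g(\rho_1,\xi)+Hp_1)t}+2^{(g(\rho_2,\xi)+Hp_3)t}\Bigr).
\]
Take logarithms, divide by $t$, and use that $N\log_2n=(h(\kappa)+o(1))t$.
\end{proof}

\section{Improving on Strassen's exponent}\label{sec:numbers}

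We now prove the two bounds of Theorem~\ref{th:uncond} by choosing the
parameters in Theorem~\ref{th:cube}. Throughout this section,
$T\in\FF^n\otimes\FF^n\otimes\FF^n$ is nonzero, $n\ge2$, and $F$ is a spectral
point whose exponents are ordered as
\[
p_2\le p_1\le p_3 .
\]
We put $\gamma=\log_nF(T)$. By Lemma~\ref{lem:spectrum} it suffices to bound
$\gamma$.

\subsection{A bound in terms of \texorpdfstring{$\omega$}{omega}}

\begin{lemma}\label{lem:omega}
We have $\gamma\le2\omega/3-(\omega-2)^2/19$.
\end{lemma}

\begin{proof}
Take $\rho_1=\rho_2=1/4$ and $\xi^2=(\omega-2)/3$. Then $\xi^2\le1/3$, so
$\xi<3/4$. Write $g_0=g(1/4,\xi)=\frac34\varphi(4\xi/3)$. Since $h(1/2)=1$,
Theorem~\ref{th:cube} gives $\gamma\le g_0+H(p_2+p_3)$. By \eqref{eq:strassen}
we have $\gamma\le2p_1$, and so $p_2+p_3\le\omega-\gamma/2$. Hence
$\gamma\le2(g_0+H\omega)/(2+H)$, that is,
\begin{equation}\label{eq:gap}
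\gamma-\frac{2\omega}3\le
\frac{2}{3(2+H)}\bigl(3g_0-2\omega\varphi(\xi)\bigr).
\end{equation}
For $0\le u\le1$ we have
$\varphi(u)\ln2=\sum_{j\ge1}\frac{u^{2j}}{2j(2j-1)}$. The coefficients with
$j\ge2$ add up to $\ln2-\frac12<\frac15$, so
\[
\tfrac12u^2\le\varphi(u)\ln2\le\tfrac12u^2+\tfrac15u^4 .
\]
It follows that
\[
\bigl(3g_0-2\omega\varphi(\xi)\bigr)\ln2
\le2\xi^2+\tfrac{64}{45}\xi^4-\omega \xi^2
\le\tfrac32\xi^4-(\omega-2)\xi^2=-\tfrac16(\omega-2)^2 .
\]
Since $H\le1$, the right-hand side of \eqref{eq:gap} is at most
$-(\omega-2)^2/(27\ln2)$. Finally, $27\ln2<19$.
\end{proof}

\subsection{A numerical bound}

Here we choose the two radii according to $F$, so that the server with the
larger exponent reads the smaller ball.

\begin{lemma}\label{lem:numeric}
If $\omega\le9/4$, then $\gamma<1.4648$.
\end{lemma}

\begin{proof}
By \eqref{eq:strassen} we may assume that $p_1+p_2>1.46$. Then $p_1>0.73$ and
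$p_3<0.79$, so $\Delta=p_3-p_1$ lies in $[0,0.06]$. Take
\[
\xi=\tfrac23,\qquad \rho_1=\tfrac15+\tfrac13\Delta,\qquad
\rho_2=\tfrac15-\tfrac13\Delta .
\]
Then $\kappa=2/5$ and $H=h(1/6)$. Put
$g_0=g(1/5,2/3)=\frac45(1-h(1/12))$. We use the numerical values
\[
0.97095<h(\tfrac25)<0.97096,\quad
0.65002<h(\tfrac16)<0.65003,\quad
0.41381<h(\tfrac1{12}).
\]

From the identity $u\varphi'(u)-\varphi(u)=-\frac12\log_2(1-u^2)$ we get
\[
\frac{\partial g}{\partial\rho}(\rho,\tfrac23)
=-\tfrac12\log_2\Bigl(1-\frac4{9(1-\rho)^2}\Bigr).
\]
For $\rho\in[0.18,0.22]$ the argument of the logarithm lies in $[0.26,0.34]$, so
the derivative lies in $[3/4,1]$. Using $H>7/12$, we obtain
\begin{align*}
g(\rho_1,\xi)+Hp_1&\le g_0+\tfrac13\Delta+Hp_3-H\Delta
\le g_0+Hp_3-\tfrac14\Delta,\\
g(\rho_2,\xi)+Hp_3&\le g_0+Hp_3-\tfrac14\Delta .
\end{align*}
Theorem~\ref{th:cube} now gives
\[
h(\tfrac25)\,\gamma\le g_0+c_1p_1+c_2p_2+c_3p_3,\qquad
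c_1=\tfrac14,\quad c_2=h(\tfrac25)+H-1,\quad c_3=H-\tfrac14 .
\]
The mean $c$ of $c_1,c_2,c_3$ lies in $[0.42,0.42368]$, so it exceeds both $c_1$
and $c_3$. As $p_2$ is the smallest exponent,
\[
\sum_\ell c_\ell p_\ell
=c\sum_\ell p_\ell-(c-c_1)(p_1-p_2)-(c-c_3)(p_3-p_2)\le\tfrac94c .
\]
Since $g_0<0.46896$, we conclude that
$\gamma<(0.46896+0.95328)/0.97095<1.4648$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uncond}]
The first bound is Lemma~\ref{lem:omega}. The second follows from
Lemma~\ref{lem:numeric} and the inequality $\omega\le9/4$, which holds over
every field \cite{OpenAI,DLSW}.
\end{proof}

\begin{remark}
The saving in Lemma~\ref{lem:omega} vanishes at $\omega=2$. There the quadratic
terms of $3g_0$ and $2\omega\varphi(\xi)$ cancel exactly, so the argument does
not go below the exponent $4/3$. Theorem~\ref{th:main} itself has no such limit,
and any better additive scheme can be substituted in it.
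\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} J.~Alman and B.~Li.
Asymptotic rank speedup theorems, revisited. arXiv:2605.21738, 2026.

\bibitem{BIM} A.~Beimel, Y.~Ishai and T.~Malkin.
Reducing the servers computation in private information retrieval: PIR with
preprocessing. In \emph{CRYPTO}, 2000.

\bibitem{BK} A.~Bj\"orklund and P.~Kaski.
The asymptotic rank conjecture and the set cover conjecture are not both true.
In \emph{STOC}, 2024.

\bibitem{BCLSZ} J.~Bri\"et, M.~Christandl, I.~Leigh, A.~Shpilka and J.~Zuiddam.
Discreteness of asymptotic tensor ranks. \emph{Discrete Analysis}, 2025:15.

\bibitem{BCS} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi.
\emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{CGKS} B.~Chor, O.~Goldreich, E.~Kushilevitz and M.~Sudan.
Private information retrieval. \emph{J. ACM} 45, 1998.

\bibitem{CHNVZ} M.~Christandl, K.~Hoeberechts, H.~Nieuwboer, P.~Vrana and
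J.~Zuiddam. Asymptotic tensor rank is characterized by polynomials.
arXiv:2411.15789, 2024.

\bibitem{CLP} E.~Croot, V.~F.~Lev and P.~P.~Pach.
Progression-free sets in $\ZZ_4^n$ are exponentially small.
\emph{Ann. of Math.} 185, 2017.

\bibitem{DLSW} M.~L.~Do\u{g}an, V.~Lysikov, K.~Sakabe and M.~Walter.
Tensor value and the 9/4 bound for matrix multiplication.
arXiv:2611.09716, 2026.

\bibitem{Dub} M.~Dubiner.
Bucketing coding and information theory for the statistical high-dimensional
nearest-neighbor problem. \emph{IEEE Trans. Inform. Theory} 56, 2010.

\bibitem{HR} A.~Henzinger and S.~Ragavan.
Two-server private information retrieval in sublinear time and quasilinear
space. In \emph{EUROCRYPT}, 2026. IACR ePrint 2025/2008.

\bibitem{HRb} A.~Henzinger and S.~Ragavan.
Doubly-efficient private information retrieval from modular forms.
arXiv:2611.11859, 2026.

\bibitem{Hru} P.~Hrube\v{s}.
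A subquadratic upper bound on sum-of-squares composition formulas.
In \emph{CCC}, 2024.

\bibitem{KM} P.~Kaski and M.~Micha{\l}ek.
A universal sequence of tensors for the asymptotic rank conjecture.
In \emph{ITCS}, 2025.

\bibitem{LLFP} A.~Lazzaretti, Z.~Liu, B.~Fisch and C.~Papamanthou.
Multi-server doubly efficient PIR. IACR ePrint 2024/829.

\bibitem{Li} B.~Li.
Semidirect sums of tensors and the matrix multiplication exponent.
arXiv:2611.04175, 2026.

\bibitem{OpenAI} OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Pratt} K.~Pratt.
A stronger connection between the asymptotic rank conjecture and the set cover
conjecture. In \emph{STOC}, 2024.

\bibitem{Str87} V.~Strassen.
Relative bilinear complexity and matrix multiplication.
\emph{J. Reine Angew. Math.} 375/376, 1987.

\bibitem{Str88} V.~Strassen.
The asymptotic spectrum of tensors. \emph{J. Reine Angew. Math.} 384, 1988.

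\end{thebibliography}

\end{document}
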